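\documentclass[english]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand\Cr{\mathrm{Cr}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\F{\mathbb{F}}
\newcommand\p{\mathbb{P}}
\newcommand\Oc{\mathcal{O}}
\newcommand\Hc{\mathcal{H}}
\newcommand\kk{\mathrm{k}}

\title{Finite and amenable quotients of groups of plane Cremona transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E07, 20E26, 22D55}

\begin{document}

\begin{abstract}
We study the group $\Gamma_q$ generated by $\PGL(3,\F_q)$ and the standard quadratic transformation. For $q\ge 10^4$, we show that it has property $(\tau)$, that its amenable quotients are finite, and that its hyperbolic quotients have property (T), although $\Gamma_q$ itself has the Haagerup property.

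Cantat's question on the residual finiteness of finitely generated subgroups of the plane Cremona group reduces to the groups $\Gamma_q$. We do not answer it, but we prove that it is equivalent to the same question for residual amenability.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{Cor17}, Y.~Cornulier records the following question of S.~Cantat: ``for $d\ge 2$, and any field $K$, is $\Cr_d(K)$ locally residually finite (i.e.\ is every finitely generated subgroup residually finite)?''\\

The case of the plane is raised again in the recent survey of A.~Lonjou \cite{Lon25}: ``are finitely generated subgroups of the Cremona group of rank $2$ residually finite?''\\

For a field $\kk$, we write $\Cr_2(\kk)$ for the group of birational transformations of $\p^2_\kk$. Finitely generated groups of \emph{automorphisms} of a variety are residually finite \cite{BL83}, because they can be made to act on finite sets of points. Birational maps act only partially on these sets. This suffices to make Cremona groups sofic \cite{Cor13}, but gives no finite quotient.

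For a prime power $q$, we set
$$\Gamma_q=\langle \PGL(3,\F_q),\sigma\rangle\subseteq \Cr_2(\F_q),\qquad \sigma\colon (X:Y:Z)\dashrightarrow (YZ:XZ:XY).$$
Every finitely generated subgroup of $\Cr_2(\kk)$, over any field, is separated by homomorphisms to the groups $\Gamma_q$ with $q$ large (Lemma~\ref{Lem:Special}). The question is therefore about the finite quotients of these groups.\\

The geometry of $\Gamma_q$ is that of a negatively curved group. It acts properly on a real hyperbolic space of infinite dimension, so it has the Haagerup property, and every countable group embeds in one of its quotients (Remark~\ref{Rem:Haagerup}). It also acts with unbounded orbits on a CAT(0) cube complex \cite{LU21}. One might thus hope that it behaves like a Kleinian group, that some subgroup of finite index maps onto $\mathbb{Z}$, and that finite quotients can be obtained from cubulated hyperbolic ones through Agol's theorem \cite{Ago13}. The opposite happens.

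\begin{theorem}\label{ThmTau}
If $q\ge 10^4$, the group $\Gamma_q$ has property $(\tau)$. Moreover, no subgroup of finite index of $\Gamma_q$ has an infinite amenable quotient.
\end{theorem}

Property $(\tau)$ \cite{LZ89} means that the Cayley graphs of all the finite quotients, with respect to a fixed finite generating set, are uniformly expanding.

The reason lies in the de Jonqui\`eres subgroup
$$N=\left\{(x,y)\dashrightarrow \Big(x,\frac{\alpha y+\beta}{\gamma y+\delta}\Big)\ \Big|\ \begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}\in \SL\Big(2,\F_q\Big[x,\frac{1}{x^q-x}\Big]\Big)\right\}$$
of $\Gamma_q$. Killing any one of its non-trivial elements makes the whole group rigid.

\begin{theorem}\label{ThmT}
Let $q\ge 10^4$, and let $Q$ be a quotient of $\Gamma_q$ such that $N\to Q$ is not injective. Then $Q$ has Kazhdan's property $\mathrm{(T)}$, with Kazhdan constant at least $\frac1{15}$ for the image of $\PGL(3,\F_q)\cup\{\sigma\}$.

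This applies to every word-hyperbolic quotient, and to every quotient which is linear over a field whose characteristic does not divide $q$.
\end{theorem}

By \cite{NR98}, no infinite hyperbolic quotient of $\Gamma_q$ can then act properly on a CAT(0) cube complex. Hyperbolicity alone is of no help either, since a hyperbolic group that is not residually finite was recently constructed in \cite{OAI26}.

The closest earlier results concern subgroups rather than quotients. Infinite Kazhdan subgroups of $\Cr_2(\mathbb{C})$ are conjugate into $\PGL(3,\mathbb{C})$ \cite{Can11}, whereas in dimension at least $3$ there are large Kazhdan groups of tame automorphisms over finite fields \cite{CK23}. Like \cite{CK23}, we use angles between spaces of fixed vectors, an idea which comes from \cite{DJ02,EJ10}, and we conclude with an inequality $D^2\ge cD$ as in \cite{Oza16}. Here, no argument valid for all unitary representations can work, because $\Gamma_q$ is not a Kazhdan group. We use instead two arithmetic theorems, due to Serre and to Drinfeld, and combine them with the symmetry of the three base-points of $\sigma$.\\

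Our results fall short of answering Cantat's question: we do not know whether $\Gamma_q$ has any non-trivial finite quotient. They do show that two natural weakenings of it are no weaker.

\begin{theorem}\label{ThmEq}
The following assertions are equivalent:
\begin{enumerate}
\item for every field $\kk$, finitely generated subgroups of $\Cr_2(\kk)$ are residually finite;
\item for every field $\kk$, finitely generated subgroups of $\Cr_2(\kk)$ are residually amenable;
\item for every $q\ge 10^4$, the group $\Gamma_q$ is residually finite.
\end{enumerate}
Similarly, if all the groups $\Cr_2(\kk)$ are locally embeddable into amenable groups, then they are all locally embeddable into finite groups.
\end{theorem}

\section{The group $\Gamma_q$ and its de Jonqui\`eres subgroup}\label{Sec:Jonq}
\subsection{Some elements and subgroups}
We use the affine coordinates $x=X/Z$, $y=Y/Z$, and denote a transformation by the image of $(x,y)$, so that $\sigma=(1/x,1/y)$.

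\begin{definition}\label{Def:Groups}
\begin{enumerate}
\item We write $L=\PGL(3,\F_q)$, and
$$c_1=(0:1:0),\qquad c_2=(1:0:0),\qquad c_3=(0:0:1).$$
The stabiliser of $c_1$ in $L$ is denoted by $L_1$. The involution $\theta=(y,x)\in L$ exchanges $c_1$ and $c_2$.
\item We write $\Oc=\F_q[x,\frac{1}{x^q-x}]$ for the ring of functions on $\p^1$ which are regular outside $\p^1(\F_q)$. Thus $N\simeq\SL(2,\Oc)/\{\pm1\}$.
\item We let $G_1\subseteq N$ be the image of $\SL(2,\F_q)$, and set $G_2=\theta G_1\theta$. These two groups commute. They contain respectively $\tau_1=(x,-1/y)$ and $\tau_2=(-1/x,y)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{Lem:Gen}
The following hold:
\begin{enumerate}
\item $\tau_1\in L\sigma L\sigma L$ and $\sigma=\tau_1\tau_2\circ(-x,-y)$.
\item The group $\Gamma_q$ contains $\PGL(2,\F_q)\times\PGL(2,\F_q)$ and $N$, and is generated by $L$ and $N$.
\item The group $L_1$ normalises $N$.
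\item The group $N$ is not amenable, and contains an infinite elementary abelian $p$-group, where $p$ is the characteristic of $\F_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ We have $\sigma\circ(x,y+1)\circ\sigma=(x,1-\frac1{y+1})$. Composing on both sides with $(x,y-1)$ gives $\tau_1$. The second formula is clear.

$(2)$ The element $\tau_1$ and the maps $(x,ay+b)$ generate one factor of $\PGL(2,\F_q)^2$, and conjugation by $\theta$ gives the other. Composing $(1/x,y)$ with the linear map $(1/x,y/x)$, we find $(x,y/x)\in\Gamma_q$. Its conjugates by translations, together with the maps $(x,ay)$, generate all the maps $(x,uy)$ with $u\in\Oc^*$. Conjugating $(x,y+1)$ by these gives the maps $(x,y+u)$.

By the partial fraction decomposition, $\Oc^*$ generates $\Oc$ additively. So $\Gamma_q$ contains $(x,y+\beta)$ for every $\beta\in\Oc$. These maps and their conjugates by $\tau_1$ generate $N$, because $\Oc$ is Euclidean. Finally, $\sigma\in\langle L,N\rangle$ by $(1)$.

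$(3)$ An element of $L_1$ has the form
$$\Big(\frac{ax+b}{cx+d},\ y\Big)\circ\Big(x,\ \frac{\lambda y+ex+f}{cx+d}\Big).$$
The first factor induces an automorphism of $\Oc$, and the second is given by a matrix of $\GL(2,\Oc)$. Both normalise $N$.

$(4)$ The group $\SL(2,\F_q[x])$ is a lattice in $\SL(2,\F_q((1/x)))$, so it is not amenable. The maps $(x,y+\beta)$ form the required $p$-group.
\end{proof}

\subsection{Congruence subgroups and the tree}
We recall the two arithmetic results that we need. The first applies because $\Oc$ is the ring of $S$-integers of a global function field, with $|S|=q+1\ge2$.

\begin{proposition}[{Serre \cite[Proposition 2 and Th\'eor\`eme 2]{Ser70}}]\label{Prop:Serre}
Every non-central normal subgroup of $\SL(2,\Oc)$ contains the kernel of $\SL(2,\Oc)\to\SL(2,\Oc/I)$, for some non-zero ideal $I$.
\end{proposition}

Let $\Sigma=\SL(2,\F_q[x])$, and let $T$ be the set of vertices of the Bruhat--Tits tree of $\SL(2,\F_q((1/x)))$. This tree is $(q+1)$-regular. The group $\Sigma$ preserves its bipartition and has finite stabilisers. By \cite[II.1.6]{Ser80}, there are adjacent vertices $o_0,o_1$ with stabilisers
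$$\Sigma_0=\SL(2,\F_q),\qquad \Sigma_1=\left\{\begin{pmatrix}a&\beta\\0&a^{-1}\end{pmatrix}\ \Big|\ a\in\F_q^*,\ \deg\beta\le1\right\},$$
and $\Sigma_0$ permutes the neighbours of $o_0$ transitively.

For a non-zero $f\in\F_q[x]$, let $\Delta_f\subseteq\Sigma$ be the kernel of the reduction modulo $f$. We give to the class of a vertex $o$ in $\Delta_f\backslash T$ the weight $1/|\mathrm{Stab}_{\Delta_f}(o)|$. The adjacency operator $A$, which sums a function over the neighbours of a vertex, acts on the resulting space $\ell^2(\Delta_f\backslash T)$.

\begin{proposition}[{Drinfeld \cite{Dri88}; see \cite{Mor94}}]\label{Prop:Drinfeld}
If $\varphi\in\ell^2(\Delta_f\backslash T)$ has integral zero on each of the two classes of the bipartition, then $\|A\varphi\|\le2\sqrt q\,\|\varphi\|$.
\end{proposition}

This is the Ramanujan--Petersson conjecture for $\GL(2)$ over $\F_q(x)$, read at the place at infinity. The cuspidal spectrum is tempered by \cite{Dri88}, the continuous spectrum is unitarily induced, and the residual spectrum gives only the functions which are constant on both classes.

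\subsection{An angle estimate}
\begin{definition}
A unitary representation of $\Gamma_q$ is \emph{degenerate} if its restriction to $N$ is not faithful.
\end{definition}

The next estimate restricts Proposition~\ref{Prop:Drinfeld} to the orbits of $o_0$ and $o_1$. This device is due to Morgenstern \cite{Mor95}.

\begin{lemma}\label{Lem:Angle}
Let $\Hc$ be a degenerate representation, and let $P_1$ be the orthogonal projection onto $\Hc^{G_1}$. If $u\in\Hc$ is fixed by $L_1$ and is orthogonal to $\Hc^N$, then
$$\|P_1u\|^2\le\frac4{q+1}\,\|u\|^2.$$
\end{lemma}

\begin{proof}
By Proposition~\ref{Prop:Serre}, the group $\SL(2,\Oc)$ acts on $\Hc$ through $\SL(2,\Oc/f\Oc)$, for some $f\in\F_q[x]$ coprime to $x^q-x$. Since $\Oc/f\Oc=\F_q[x]/(f)$, this finite group is equal to $\Sigma/\Delta_f$. Hence $V=(\Hc^N)^\perp$ is a representation of $\Sigma/\Delta_f$ without non-zero fixed vector.

The image of $\Sigma_1$ in $N$ lies in $L_1$, so it fixes $u$. We can therefore define a $\Sigma$-equivariant map $F\colon T\to V$ by $F(\gamma o_1)=\gamma u$ for $\gamma\in\Sigma$, and $F=0$ outside $\Sigma o_1$. The map $AF$ is also equivariant, and $(AF)(o_0)=(q+1)P_1u$.

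For $w\in V$, the function $\varphi_w=\langle F(\cdot),w\rangle$ has finite support in $\Delta_f\backslash T$, contained in one class of the bipartition. Its integral is proportional to $\sum_{\gamma\in\Sigma/\Delta_f}\langle\gamma u,w\rangle$, which is zero. Proposition~\ref{Prop:Drinfeld} gives $\|A\varphi_w\|^2\le4q\|\varphi_w\|^2$.

We sum this over an orthonormal basis of $V$, and keep on the left only the vertices of $\Sigma o_0$. The total weight of $\Delta_f\backslash\Sigma o_i$ is $[\Sigma:\Delta_f]/|\Sigma_i|$, so
$$\frac{(q+1)^2\,\|P_1u\|^2}{|\Sigma_0|}\le\frac{4q\,\|u\|^2}{|\Sigma_1|}.$$
The result follows, as $|\Sigma_0|=(q+1)q(q-1)$ and $|\Sigma_1|=q^2(q-1)$.
\end{proof}

\section{The three base-points of $\sigma$, and the proofs of Theorems~\ref{ThmTau} and~\ref{ThmT}}\label{Sec:Main}
In this section $q\ge10^4$, so that $\frac4{q+1}\le\varepsilon^2$ with $\varepsilon=\frac1{50}$. We fix a degenerate representation $\Hc$.

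\subsection{The vectors attached to the points of the plane}
\begin{definition}
For $c\in\p^2(\F_q)$, choose $g\in L$ with $g(c_1)=c$ and set $N_c=gNg^{-1}$. By Lemma~\ref{Lem:Gen}, this does not depend on $g$. We denote by $\Pi_c$ the orthogonal projection onto $\Hc^{N_c}$.

For a vector $v\in\Hc^L$, we write $s_c=v-\Pi_cv$, and $s_i=s_{c_i}$.
\end{definition}

For $g\in L$ we have $gs_c=s_{g(c)}$. In particular, all the $s_c$ have the same norm, which we call $r$. Our aim is to show that they are positively correlated.

Let $P_1,P_2$ be the orthogonal projections onto $\Hc^{G_1}$ and $\Hc^{G_2}$. They commute with each other, and with $\PGL(2,\F_q)^2$, in which $G_1$ and $G_2$ are normal. We obtain an orthogonal decomposition $v=m+b_1+b_2+z$, where
$$m=P_1P_2v,\quad b_1=(1-P_1)P_2v,\quad b_2=P_1(1-P_2)v,\quad z=(1-P_1)(1-P_2)v.$$
The maps $(ax+b,a'y+b')$ belong to both $L$ and $\PGL(2,\F_q)^2$, so they fix each of these four vectors.

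\begin{lemma}\label{Lem:Pieces}
For $i=1,2$, the following hold:
\begin{enumerate}
\item $s_i=b_i+z+e_i$, where the three terms are orthogonal and $\|e_i\|\le\varepsilon r$.
\item $\|\tau_ib_i-b_i\|^2\ge2\|b_i\|^2$ and $\|\tau_iv-v\|^2\ge2(1-\varepsilon^2)r^2$.
\item $\sigma m=m$ and $\sigma b_i=\tau_ib_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $\theta$ if necessary, we may assume that $i=1$.

$(1)$ Since $G_1\subseteq N$, the vector $\Pi_{c_1}v$ is fixed by $P_1$. Hence
$$(1-P_1)s_1=(1-P_1)v=b_1+z.$$
We set $e_1=P_1s_1$. The vector $s_1$ is fixed by $L_1$ and orthogonal to $\Hc^N$, so Lemma~\ref{Lem:Angle} gives $\|e_1\|\le\varepsilon r$.

$(2)$ Let $w$ be either $b_1$ or $b_1+z$. It is fixed by the upper triangular subgroup $B$ of $\SL(2,\F_q)$, and $P_1w=0$. The complement of $B$ in $\SL(2,\F_q)$ is the double coset corresponding to $\tau_1$, and has $q|B|$ elements. Therefore
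$$0=(q+1)\langle P_1w,w\rangle=\|w\|^2+q\,\langle\tau_1w,w\rangle.$$
So $\langle\tau_1w,w\rangle\le0$, and $\|\tau_1w-w\|^2\ge2\|w\|^2$. For $w=b_1$ this is the first inequality. For $w=b_1+z$, we have $\tau_1w-w=\tau_1v-v$ and $\|w\|^2=r^2-\|e_1\|^2$, which gives the second.

$(3)$ We write $\sigma=\tau_1\tau_2\circ(-x,-y)$. All three factors fix $m$, and the last two fix $b_1$.
\end{proof}

This decomposition involves only two of the base-points of $\sigma$. We now let the third one play its part.

\begin{proposition}\label{Prop:Corr}
For every $v\in\Hc^L$ and all $c,c'\in\p^2(\F_q)$, we have $\mathrm{Re}\,\langle s_c,s_{c'}\rangle\ge r^2/10$.
\end{proposition}

\begin{proof}
We may assume that $r>0$ and $c\neq c'$. As $L$ is $2$-transitive on $\p^2(\F_q)$, we may also assume that $(c,c')=(c_1,c_2)$.

By Lemma~\ref{Lem:Pieces}, we have $v-s_1-s_2=m-z-e_1-e_2$, and $\sigma$ fixes $m$. Hence
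$$\|(\sigma-1)(v-s_1-s_2)\|\le2\|z\|+4\varepsilon r.$$
The permutations of the homogeneous coordinates commute with $\sigma$, fix $v$, and permute $s_1,s_2,s_3$. The same bound thus holds for $v-s_2-s_3$ and for $v-s_1-s_3$. The difference of these two vectors is $s_1-s_2=b_1-b_2+e_1-e_2$, so
\begin{equation}\label{Eq:Upper}
\|(\sigma-1)(b_1-b_2)\|\le4\|z\|+12\varepsilon r.
\end{equation}

On the other hand, $\sigma$ commutes with $P_1$ and $P_2$, so $(\sigma-1)b_1$ and $(\sigma-1)b_2$ are orthogonal. Lemma~\ref{Lem:Pieces} gives
\begin{equation}\label{Eq:Lower}
\|(\sigma-1)(b_1-b_2)\|^2\ge2\|b_1\|^2+2\|b_2\|^2\ge4\big((1-\varepsilon^2)r^2-\|z\|^2\big).
\end{equation}

Suppose that $\|z\|\le0.38\,r$. The square of the right-hand side of \eqref{Eq:Upper} is then at most $(1.76\,r)^2<3.1\,r^2$, whereas the right-hand side of \eqref{Eq:Lower} exceeds $3.4\,r^2$. This is impossible, so $\|z\|>0.38\,r$.

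Finally, we have
$$\langle s_1,s_2\rangle=\|z\|^2+\langle b_1+z,e_2\rangle+\langle e_1,s_2\rangle,$$
and the real part of this is at least $(0.38^2-2\varepsilon)r^2=0.1044\,r^2$.
\end{proof}

\subsection{The spectral gap}
The first part of Theorem~\ref{ThmT} is contained in the next statement, since every unitary representation of $Q$ is a degenerate representation of $\Gamma_q$.

\begin{proposition}\label{Prop:Gap}
If $\Hc$ has no non-zero $\Gamma_q$-invariant vector, then for every unit vector $u\in\Hc$ there is $g\in L\cup\{\sigma\}$ with $\|gu-u\|>\frac1{15}$.
\end{proposition}

\begin{proof}
Let $D$ be the average of the projections $1-\Pi_c$, for $c\in\p^2(\F_q)$. It commutes with $L$, and we view it as a positive operator on $\Hc^L$. For $v\in\Hc^L$, the vector $Dv$ is the average of the $s_c$. Hence $\langle Dv,v\rangle=r^2$, and $\|Dv\|^2\ge r^2/10$ by Proposition~\ref{Prop:Corr}. This means that $D^2\ge D/10$, so the spectrum of $D$ lies in $\{0\}\cup[\frac1{10},1]$.

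A vector in the kernel of $D$ is fixed by $L$ and by $N$, hence by $\Gamma_q$, and is thus zero. Consequently $D\ge\frac1{10}$, which says that $r^2\ge\|v\|^2/10$. By Lemma~\ref{Lem:Pieces},
\begin{equation}\label{Eq:Tau}
\|\tau_1v-v\|^2\ge\frac{1-\varepsilon^2}5\,\|v\|^2\qquad\text{for every }v\in\Hc^L.
\end{equation}

Suppose that $L\cup\{\sigma\}$ moves the unit vector $u$ by at most $\frac1{15}$, and let $v$ be the average of $u$ over $L$. Then $\|u-v\|\le\frac1{15}$, so $\|v\|^2\ge1-\frac1{225}$ and $\|\sigma v-v\|\le\frac15$. Since $\tau_1\in L\sigma L\sigma L$, we get $\|\tau_1v-v\|^2\le(\frac25)^2=0.16$. The right-hand side of \eqref{Eq:Tau} exceeds $0.19$, a contradiction.
\end{proof}

\begin{corollary}\label{Cor:Quot}
Let $q\ge10^4$.
\begin{enumerate}
\item A quotient of $\Gamma_q$ which is hyperbolic, or linear in characteristic different from $p$, has property $\mathrm{(T)}$.
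\item The group $\Gamma_q$ has property $(\tau)$.
\item If $\Lambda\subseteq\Gamma_q$ has finite index, every amenable quotient of $\Lambda$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
$(1)$ Such a quotient contains no infinite elementary abelian $p$-group, so $N$ does not embed in it (Lemma~\ref{Lem:Gen}).

$(2)$ Representations with finite image are degenerate, and the constant of Proposition~\ref{Prop:Gap} does not depend on the representation.

$(3)$ Let $\Lambda/M$ be amenable, and let $K$ be the intersection of the finitely many conjugates of $M$ in $\Gamma_q$. If $\Lambda_0$ is the intersection of the conjugates of $\Lambda$, then $\Lambda_0/K$ embeds in a finite power of $\Lambda/M$. So $\Gamma_q/K$ is amenable, and $N$ does not embed in it. An amenable discrete group with property (T) is finite \cite[Theorem~1.1.6]{BHV08}. Hence $\Gamma_q/K$ is finite, and so is $\Lambda/M$.
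\end{proof}

This ends the proofs of Theorems~\ref{ThmTau} and~\ref{ThmT}.

\begin{remark}\label{Rem:Haagerup}
The assumption on $N$ cannot be dropped. The plane Cremona group acts on a real hyperbolic space of infinite dimension, with a point $\ell$ such that $\cosh d(\ell,g\ell)=\deg g$ (see \cite{Can11}). Over $\F_q$ there are only finitely many maps of each degree, so the action of $\Gamma_q$ is metrically proper. The hyperbolic distance is conditionally of negative type \cite[\S2.6]{BHV08}. Thus $\Gamma_q$ has the Haagerup property, and does not have property (T).

Moreover, $\Gamma_q$ contains the loxodromic H\'enon map $(y,y^2-x)$ and is not virtually cyclic. By \cite[Theorems 6.8 and 8.1]{DGO17}, every countable group embeds in a quotient of $\Gamma_q$.
\end{remark}

\section{Approximation by finite and by amenable groups}
\subsection{Reduction to the groups $\Gamma_q$}
Specialisation to finite fields is a standard tool (see \cite{Cor13}). We give the argument in a form which uses triples of polynomials with common factors allowed, as in \cite[\S2.2]{BF13}.

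\begin{lemma}\label{Lem:Special}
Let $\kk$ be a field, let $\Lambda\subseteq\Cr_2(\kk)$ be finitely generated, and let $\Omega\subseteq\Lambda$ be finite. There exist $q\ge10^4$ and a homomorphism $\Lambda\to\Gamma_q$ which is injective on $\Omega$.
\end{lemma}

\begin{proof}
We fix a finite symmetric generating set of $\Lambda$, and represent each generator by a triple of homogeneous polynomials. By substitution, each word $w$ gives a non-zero triple $F_w$. The word is trivial in $\Lambda$ if and only if the $2\times2$ minors of the matrix with rows $F_w$ and $(X,Y,Z)$ vanish.

Let $R\subseteq\kk$ be a finitely generated ring which contains the coefficients of the generators. We enlarge $R$ so as to invert the following finitely many elements:
\begin{enumerate}
\item for each generator $g$, a non-zero coefficient of $F_w$, where $w$ is the word $gg^{-1}$;
\item for any distinct $g,h\in\Omega$, a non-zero coefficient of a minor associated with a word for $g^{-1}h$.
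\end{enumerate}
We reduce modulo a maximal ideal of $R$. The residue field $\F$ is finite. By $(1)$, the generators reduce to birational maps. Minors which vanish still vanish after reduction, so we obtain a homomorphism $\Lambda\to\Cr_2(\F)$. By $(2)$, it is injective on $\Omega$.

By the Noether--Castelnuovo theorem, $\Cr_2(\overline{\F})$ is generated by $\PGL(3,\overline{\F})$ and $\sigma$. The image of $\Lambda$ is finitely generated, so it lies in $\Gamma_q$ for some finite subfield $\F_q\subseteq\overline{\F}$, which we can take as large as we like.
\end{proof}

The first part of Theorem~\ref{ThmEq} follows. Indeed, $(1)\Rightarrow(2)$ is clear, $(2)\Rightarrow(3)$ is given by Corollary~\ref{Cor:Quot}, and $(3)\Rightarrow(1)$ by Lemma~\ref{Lem:Special}.

\subsection{Local embeddings}
A group $G$ is \emph{locally embeddable} into a class of groups if every finite subset $\Omega\subseteq G$ admits an injective map $\iota$ to a group of the class, such that $\iota(gh)=\iota(g)\iota(h)$ whenever $g,h,gh\in\Omega$.

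\begin{lemma}\label{Lem:Cover}
For $q\ge10^4$, the group $\Gamma_q$ is a quotient of a finitely presented group $\widetilde\Gamma_q$ whose amenable quotients are all finite.
\end{lemma}

\begin{proof}
Let $J\subseteq\Gamma_q$ be generated by $N$, $L_1$ and $G_2$. It contains $\PGL(2,\F_q)^2$, hence $\sigma$, and is contained in $\PGL(2,\Oc)\rtimes\PGL(2,\F_q)$. As $\Oc^*$ is finitely generated, $N$ has finite index in $J$. The group $\SL(2,\Oc)$ is finitely presented, because $q+1\ge3$ \cite{Stu76}, and so is $J$.

We define $\widetilde\Gamma_q$ by adding to $L*_{L_1}J$ finitely many relations which hold in $\Gamma_q$: those giving $\theta g\theta\in G_2$ for $g\in G_1$, and those saying that $\sigma$ commutes with the permutations of the coordinates. The groups $L$ and $J$ embed in $\widetilde\Gamma_q$, since they embed in its quotient $\Gamma_q$. Moreover, $\widetilde\Gamma_q$ is generated by $L$ and $N$.

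Apart from relations inside $L$ and inside $J$, the added relations are the only ones used in Lemma~\ref{Lem:Angle}, Lemma~\ref{Lem:Pieces} and Propositions~\ref{Prop:Corr} and~\ref{Prop:Gap}. (The identities of Lemma~\ref{Lem:Gen}(1) take place in $J$.) These statements therefore hold for $\widetilde\Gamma_q$. An amenable quotient of $\widetilde\Gamma_q$ does not contain $N$, so it has property (T) and is finite.
\end{proof}

Together with Lemma~\ref{Lem:Special}, the next result gives the second part of Theorem~\ref{ThmEq}.

\begin{corollary}
Let $q\ge10^4$. If $\Gamma_q$ is locally embeddable into amenable groups, then it is locally embeddable into finite groups.
\end{corollary}

\begin{proof}
We fix a finite presentation of $\widetilde\Gamma_q$. Let $\Omega\subseteq\Gamma_q$ be a ball for the corresponding generators, of radius larger than the lengths of the relators, and let $\iota$ be a local embedding of $\Omega$ into an amenable group. The images of the generators satisfy the relators. The subgroup that they generate contains $\iota(\Omega)$, and is an amenable quotient of $\widetilde\Gamma_q$. It is finite by Lemma~\ref{Lem:Cover}.
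\end{proof}

\begin{remark}
If Cantat's question has a positive answer in the plane, Theorem~\ref{ThmTau} shows that each $\Gamma_q$ with $q\ge10^4$ yields an infinite family of expanders. We have not tried to optimise the bound on $q$. The method gives nothing for $q=2,3$, where Lemma~\ref{Lem:Angle} is empty. We also do not know whether $\langle\PGL(3,\mathbb{Z}),\sigma\rangle\subseteq\Cr_2(\mathbb{Q})$ has property $(\tau)$.
\end{remark}

\end{document}
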